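# Diagonalizing non-Hermitian rank-structured matrices in nearly linear time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A$ be an $n\times n$ complex matrix given in hierarchical form with off-diagonal rank $r$. We compute all its eigenvalues, and a factored eigenvector matrix of polynomially bounded condition number, with backward error $\delta$ in $n\,r^{\omega-1+\eta}\operatorname{polylog}(n/\delta)$ bit operations. Here $\omega$ is the exponent of matrix multiplication and $\eta>0$ is arbitrary. The algorithm is randomized and assumes nothing about symmetry, eigenvalue separation or diagonalizability. It gives nearly linear time eigensolvers for diagonal plus low rank, banded, Toeplitz and Hankel matrices. It also computes the eigenvalues of a $k\times k$ matrix polynomial of degree $d$ in $d\,k^{\omega+\eta}\operatorname{polylog}(dk/\delta)$ bit operations.

## 1. Introduction

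Bini and Robol [5] reduce $D+UV^*$, with $D$ real diagonal and $U,V\in\mathbb C^{n\times k}$, to Hessenberg form in $O(n^2k)$ operations. Their aim is to compute eigenvalues of rank-structured matrices and of matrix polynomials quickly and stably. For fixed rank, such a matrix is described by about $n$ numbers. We show that its whole eigenproblem can be solved in about $n$ bit operations.

### 1.1 Results

Let $n\ge2$ and $h=\lceil\log_2n\rceil$. Let $\mathcal P_0,\dots,\mathcal P_h$ be partitions of $\{1,\dots,n\}$ into intervals, where $\mathcal P_0$ consists of singletons, $\mathcal P_h$ has one member, and each member of $\mathcal P_\ell$ is a union of one or two members of $\mathcal P_{\ell-1}$. We regard the intervals as nodes of a tree. A *multilevel representation of rank $r\le n$* (compare [19]) is an expression

$$A=D+\sum_{\ell=1}^h\ \bigoplus_{t\in\mathcal P_\ell}U_tV_t^*,\tag{1}$$

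where $D$ is diagonal, $U_t,V_t\in\mathbb C^{|t|\times r_t}$, and $1\le r_t\le\min(r,|t|)$.

Quasiseparable matrices of order $k$ have such a representation with $r\le 2k$. So do HODLR and HSS matrices of rank $k$ on this tree: let $U_tV_t^*$ consist of the two off-diagonal blocks of $t$.

We write $\|\cdot\|$ for the spectral norm. We count bit operations on a random access machine, and read only polylogarithmically many bits of each input number.

**Theorem 1.** Fix $0<\eta\le1$. There is a randomized algorithm whose input is $0<\delta<1/2$ and a representation (1) in which all entries of $D,U_t,V_t$ have modulus at most $1$. It uses

$$n\,r^{\omega-1+\eta}\operatorname{polylog}(n/\delta)$$

bit operations. With probability at least $1-\delta$ it returns a diagonal matrix $\Lambda$ and matrices $X,Y$ such that

$$\|A-X\Lambda X^{-1}\|\le\delta,\qquad \|Y-X^{-1}\|\le\delta,\qquad \|X\|,\|X^{-1}\|\le(n/\delta)^{O(1/\eta)}.$$

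The matrices $X$ and $Y$ are returned in factored form. Each can be applied to a unit vector, with error $\delta$, in $n\,r^{1+\eta}\operatorname{polylog}(n/\delta)$ bit operations.

Entries bounded by $M$ are handled by applying the theorem to $A/M^2$ with tolerance $\delta/M^2$. The dependence on $n$ is optimal up to logarithms. At $r=n$ the bound matches the best known exponent for dense matrices [3]. With classical matrix multiplication, a variant costs $nr^2\operatorname{polylog}(n/\delta)$ (Section 4).

**Corollary 2.** The conclusion of Theorem 1 holds for the following complex matrices, when the defining entries have modulus at most $1$. Factors $\operatorname{polylog}(n/\delta)$ are omitted.

| Matrix | Bit operations |
|---|---|
| $D+UV^*$, with $D$ any diagonal matrix and $U,V\in\mathbb C^{n\times k}$ | $nk^{\omega-1+\eta}$ |
| Banded, with half-bandwidth $k$ | $nk^{\omega-1+\eta}$ |
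| Toeplitz, Hankel, or Toeplitz plus Hankel | $n$ |
| Sparse, with a planar graph | $n^{(\omega+1)/2+\eta}$ |

**Corollary 3.** Let $P(x)=\sum_{i=0}^dP_ix^i$ with $P_i\in\mathbb C^{k\times k}$ and $\|P_i\|\le1$. In $dk^{\omega+\eta}\operatorname{polylog}(dk/\delta)$ bit operations one can compute $dk$ numbers with the following property. With probability at least $1-\delta$, they are exactly the zeros of $\det\sum_i\widetilde P_ix^i$ for some coefficients satisfying $\|\widetilde P_i-P_i\|\le\delta$. The coefficient $P_d$ may be singular.

The backward error in Theorem 1 is normwise and complex. Stability is meant as in [3]: polylogarithmically many bits of precision suffice. The logarithmic factors are not optimized, and no claim is made about practical speed.

### 1.2 Previous results

**Non-Hermitian structured matrices.** Gemignani and Robol [10] give a stable $O(n^2k)$ Hessenberg reduction for real or unitary $D$. Aurentz, Mach, Robol, Vandebril and Watkins [2] solve the polynomial eigenproblem backward stably in $O(d^2k^3)$ operations, assuming the usual number of QR iterations. For general structured matrices there are Ehrlich–Aberth methods [4] and contour integral methods [23]. All these bounds are at least quadratic in the dimension. Applying Pan's root finder [18] to the characteristic polynomial uses precision at least linear in $n$, so its bit cost is also at least quadratic.

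**Known nearly linear cases.** For Hermitian matrices, divide and conquer [8] can be accelerated by the fast multipole method [11], as proposed by Gu and Eisenstat [12]. This gives $O(r^2n\log^2n)$ flops for Hermitian HSS matrices [22, 17]. These methods rely on interlacing and on orthogonal eigenvectors. For scalar polynomials, Moroz [16] isolates well-conditioned roots in nearly linear bit complexity, using local approximations of low degree.

**Dense matrices.** Banks, Garza-Vargas, Kulkarni and Srivastava [3] diagonalize any matrix in $n^{\omega+\eta}\operatorname{polylog}(n/\delta)$ bit operations. They first add dense Gaussian noise, which separates the eigenvalues and makes the eigenvectors well conditioned. This is called *pseudospectral shattering*. There is a sparse version due to Shah, Srivastava and Zeng [21], and a deterministic version due to Colbrook [7]. None of these perturbations is designed to preserve rank structure. Shah and Silwal [20] bound the least singular value under one random low-rank perturbation.

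To my knowledge, no subquadratic bit complexity bound was known even for the eigenvalues of a general nonsymmetric tridiagonal or Toeplitz matrix.

### 1.3 Method

We use divide and conquer. Without symmetry there are two obstacles.

First, the subproblems can be arbitrarily ill conditioned. Regularizing each one in the eigenbasis of its children gives bounds that are raised to a power at every level. In Section 2 we instead add one random perturbation of the form (1), in the original basis. We prove that it makes all subproblems polynomially conditioned at once.

Second, there is no interlacing to locate the eigenvalues in a merge step. In Section 3 we cover the plane by squares, each close to few of the old eigenvalues. On each square we replace the problem by a dense eigenproblem whose size is about the rank.

## 2. Shattering that preserves rank structure

"Gaussian" means that the entries are independent with density $\pi^{-1}e^{-|z|^2}$. This density is at most $1/\pi$, so a Gaussian scalar $g$ satisfies

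$$\sup_{c\in\mathbb C}\mathbb E|g+c|^{-3/2}\le\frac1\pi\int_{|z|\le1}|z|^{-3/2}\,dA=4.\tag{2}$$

We write $\operatorname{gap}(M)$ for the least distance between two eigenvalues of $M$, counted with multiplicity, and $\mathbf 1$ for the all-ones vector.

### 2.1 Diagonal noise separates eigenvalues

The first lemma uses fractional moments of minors of the resolvent, in the spirit of Aizenman–Molchanov [1] and Minami [15].

**Lemma 4.** Let $M\in\mathbb C^{n\times n}$, let $\Gamma=\operatorname{diag}(g_1,\dots,g_n)$ have Gaussian diagonal, and let $\gamma,s>0$ and $z\in\mathbb C$. The probability that $M+\gamma\Gamma$ has at least two eigenvalues within distance $s$ of $z$ is at most $3(18ns/\gamma)^3$.

*Proof.* Put $R=(z-M-\gamma\Gamma)^{-1}$. This inverse and the Schur complements below exist almost surely.

For an index set $J$ we have $R_{JJ}=(\Sigma-\gamma\Gamma_{JJ})^{-1}$, where $\Sigma$ does not depend on $(g_a)_{a\in J}$. The determinant of $\Sigma-\gamma\Gamma_{JJ}$ is the product of its pivots in Gaussian elimination. The pivot at index $a$ is $-\gamma g_a$ plus a function of $\Sigma$ and the earlier variables. Integrating in reverse order and using (2) gives

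$$\|\det R_{JJ}\|_{L^{3/2}}\le(3/\gamma)^{|J|}.$$

Write $\varphi(w)=\det(I+wR)=1+\sum_{j\ge1}e_jw^j$. Each $e_j$ is a sum of principal minors of order $j$, so $\|e_j\|_{L^{3/2}}\le(3n/\gamma)^j/j!$. We may assume $u=18ns/\gamma\le1$. Then

$$Z=\sum_{j\ge2}|e_j|(6s)^j\qquad\text{satisfies}\qquad\|Z\|_{L^{3/2}}\le u^2.$$

If $|e_1|\le1/(4s)$, then $|1+e_1w|\ge1/2$ on the circle $|w|=2s$. Otherwise the same inequality holds on $|w|=6s$. So if $Z<1/2$, Rouché's theorem shows that $\varphi$ has at most one zero in $|w|\le s$.

The zeros of $\varphi$ are the eigenvalues of $M+\gamma\Gamma$ shifted by $-z$. Finally, $\Pr(Z\ge1/2)\le(2u^2)^{3/2}\le3u^3$. ∎

### 2.2 Low-rank noise repairs a low-rank update

A low-rank update can increase the norm of an inverse without bound. The next lemma shows that noise of the same rank limits the increase. What matters is that the factor multiplying the old norm depends neither on the dimension nor on the size of the noise.

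**Lemma 5.** Let $N_0,N\in\mathbb C^{m\times m}$ be invertible with $\operatorname{rank}(N-N_0)\le\rho$. Let $G,H\in\mathbb C^{m\times\rho}$ be independent Gaussian matrices, let $\gamma>0$, and put $M=N+\gamma GH^*$. Then

$$\mathbb E\|M^{-1}\|_F^{1/2}\le16(\rho+1)\left(\gamma^{-1/2}+\|N_0^{-1}\|_F^{1/2}\right).$$

*Proof.* Take two more independent Gaussian vectors $x,y$. Put $G'=[G\ x]$, $H'=[H\ y]$, and

$$S=\gamma^{-1}I_{\rho+1}+H'^*N^{-1}G'.$$

Almost surely $S$ and its leading $\rho\times\rho$ block are invertible, and then so is $M$. By the Woodbury formula, the Schur complement of that block is

$$\zeta:=\gamma^{-1}+y^*M^{-1}x=\frac1{(S^{-1})_{\rho+1,\rho+1}}.$$

We estimate $\mathbb E|\zeta|^{1/2}$ from both sides.

*Lower bound.* Condition on $M$, and put $w=y^*M^{-1}x$ and $F=\|M^{-1}\|_F$. Then $\mathbb E|w|^2=F^2$ and $\mathbb E|w|^4=2\,\mathbb E\|M^{-1}x\|^4\le4F^4$. Hölder's inequality,

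$$\mathbb E|w|^2\le(\mathbb E|w|^{1/2})^{4/7}(\mathbb E|w|^4)^{3/7},$$

gives $\mathbb E|w|^{1/2}\ge2^{-3/2}F^{1/2}$. The law of $w$ is symmetric, and $|2w|^{1/2}\le|\gamma^{-1}+w|^{1/2}+|\gamma^{-1}-w|^{1/2}$. Hence

$$\mathbb E|\zeta|^{1/2}\ge\tfrac14\,\mathbb E\|M^{-1}\|_F^{1/2}.\tag{3}$$

*Upper bound.* Let $u$ be uniform on the unit sphere of $\mathbb C^{\rho+1}$. We claim that every fixed matrix $T\ne0$ satisfies

$$\mathbb E|u^*Tu|^{-1/2}\le4(\rho+1)^{1/2}\|T\|^{-1/2}.\tag{4}$$

One of the Hermitian matrices $(T+T^*)/2$ and $(T-T^*)/(2i)$, call it $T'$, has norm at least $\|T\|/2$. Also $|u^*Tu|\ge|u^*T'u|$. For a Gaussian vector $g$, the variable $g^*T'g$ is a linear combination of independent standard exponential variables, with one coefficient of modulus $\|T'\|$. Its density is therefore at most $1/\|T'\|$, which gives

$$\mathbb E|g^*T'g|^{-1/2}\le2\sqrt2\,\|T'\|^{-1/2}\le4\|T\|^{-1/2}.$$

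Now write $g=\|g\|u$. The two factors are independent and $\mathbb E\|g\|^{-1}\ge(\rho+1)^{-1/2}$, so (4) follows.

For every unitary $W$, the pair $(G'W,H'W)$ has the same law as $(G',H')$. Thus $W^*SW$ has the same law as $S$. Consequently $1/\zeta$ has the law of $u^*S^{-1}u$, with $u$ independent of $S$. By (4),

$$\mathbb E|\zeta|^{1/2}\le4(\rho+1)^{1/2}\,\mathbb E\,\sigma_{\min}(S)^{1/2}.$$

The matrix $H'^*(N^{-1}-N_0^{-1})G'$ has order $\rho+1$ and rank at most $\rho$, so it is singular. Subtracting it from $S$ shows that

$$\sigma_{\min}(S)\le\gamma^{-1}+\|H'^*N_0^{-1}G'\|_F.$$

The last norm has second moment $(\rho+1)^2\|N_0^{-1}\|_F^2$. Therefore

$$\mathbb E|\zeta|^{1/2}\le4(\rho+1)\left(\gamma^{-1/2}+\|N_0^{-1}\|_F^{1/2}\right).$$

Combining this with (3) proves the lemma. ∎

### 2.3 The perturbation

Each use of Lemma 5 loses a power of the rank. To keep the total loss polynomial, we group the levels of the tree.

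Fix an integer $1\le\nu\le h$, and put

$$\beta=2^\nu,\qquad q=\lceil h/\nu\rceil,\qquad\mathcal Q_i=\mathcal P_{\min(i\nu,h)}\quad(0\le i\le q).$$

For $i\ge1$, a node $t\in\mathcal Q_i$ has at most $\beta$ children in $\mathcal Q_{i-1}$. Collect the terms of (1) that lie inside $t$ on the levels $(i-1)\nu<\ell\le\min(i\nu,h)$. Padding their generators with zero rows and concatenating them, we write their sum as $\bar U_t\bar V_t^*$. The number $\rho_t$ of columns satisfies

$$1\le\rho_t\le\min\{(\beta-1)r,\ \nu|t|\}.\tag{5}$$

Draw independently a diagonal Gaussian $\Gamma$, Gaussian matrices $G_t,H_t\in\mathbb C^{|t|\times\rho_t}$, and a Gaussian vector $\xi\in\mathbb C^n$. Put $\widetilde U_t=[\bar U_t\ \ \gamma G_t]$ and $\widetilde V_t=[\bar V_t\ \ H_t]$, and define

$$\widetilde A_0=D+\gamma\Gamma,\qquad \widetilde A_i=\widetilde A_{i-1}+\bigoplus_{t\in\mathcal Q_i}\widetilde U_t\widetilde V_t^*.$$

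The matrix $\widetilde A_i$ is block diagonal with respect to $\mathcal Q_i$. The vector $\xi$ serves only to normalize eigenvectors.

**Theorem 6.** Let $A$ and $\delta$ be as in Theorem 1. There are parameters

$$\gamma=(\delta/n)^{O(1)},\qquad K=(n/\delta)^{O(1)}\,n^{O((\log r)/\nu)},$$

with absolute implied constants, such that the following hold with probability at least $1-\delta/2$.

1. $\|\widetilde A_q-A\|\le\delta/2$, and $\|\widetilde U_t\|,\|\widetilde V_t\|\le K$ for all $t$.
2. $\operatorname{gap}(\widetilde A_i)\ge1/K$ for all $i$.
3. For all $i$ we have $\widetilde A_i=X_i\Lambda_iX_i^{-1}$, where $\Lambda_i$ is diagonal, $X_i$ is block diagonal with respect to $\mathcal Q_i$, and
$$\xi^TX_i=\mathbf 1^T,\qquad\|\Lambda_i\|,\|X_i\|,\|X_i^{-1}\|\le K.$$

*Proof.* We exclude four events, each of probability at most $\delta/8$.

*Norms.* There are $n^{O(1)}$ Gaussian variables. Outside the first event, they all have modulus at most $(n/\delta)^{O(1)}$. Choose $\gamma$ to be a sufficiently large fixed power of $\delta/n$. Then $\|\widetilde A_q-A\|\le\delta/2$, and all of $\widetilde U_t,\widetilde V_t,\widetilde A_i,\xi$ have norm at most some $M=(n/\delta)^{O(1)}$.

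*Gaps.* For $0<s<1$, take an $s/2$-net of the disc $|z|\le M$ with $O(M^2/s^2)$ points. Two eigenvalues in this disc at distance less than $s$ are both within $s$ of one net point. Condition on all $G_t,H_t$ and apply Lemma 4. The probability that this happens for some $\widetilde A_i$ is $O(qM^2(n/\gamma)^3s)$. So outside a second event, all gaps are at least some $s=(\delta/n)^{O(1)}$.

*Resolvents.* Let $a_i$ be the supremum of $\mathbb E\|(z-B)^{-1}\|_F^{1/2}$ over $z\in\mathbb C$ and over the diagonal blocks $B$ of $\widetilde A_i$. By (2), $a_0\le2\gamma^{-1/2}$.

For $t\in\mathcal Q_i$, let $N_0$ be the restriction of $z-\widetilde A_{i-1}$ to $t$, and let $N=N_0-\bar U_t\bar V_t^*$. Both are almost surely invertible, since their determinants are nonzero polynomials in the entries of $\Gamma$. They are independent of $G_t,H_t$, and $N_0$ has at most $\beta$ diagonal blocks. Lemma 5, with $G=-G_t$ and $H=H_t$, gives

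$$a_i\le16\beta r\,(\gamma^{-1/2}+\beta a_{i-1}).$$

Since $q\le2h/\nu$, induction yields

$$a_i\le2\gamma^{-1/2}(32\beta^2r)^i\le a:=2\gamma^{-1/2}(2n)^{14+2(\log_2r)/\nu}.$$

By Fubini's theorem and Markov's inequality, outside a third event,

$$\int_{|z|\le M+1}\|(z-\widetilde A_i)^{-1}\|_F^{1/2}\,dA\le(n/\delta)^{O(1)}a\qquad\text{for all }i.$$

Let $\lambda$ be an eigenvalue of $\widetilde A_i$ with spectral projector $\Pi$. The function $(z-\lambda)(z-\widetilde A_i)^{-1}$ is holomorphic for $|z-\lambda|<s$ and equals $\Pi$ at $\lambda$. Every positive power of its Frobenius norm is subharmonic. Hence

$$\|\Pi\|_F^{1/2}\le\frac{s^{1/2}}{\pi s^2}\int_{|z-\lambda|<s}\|(z-\widetilde A_i)^{-1}\|_F^{1/2}\,dA\le(n/\delta)^{O(1)}a.$$

*Normalization.* Each unit eigenvector $v$ of $\widetilde A_i$ is supported in one block. Since $\xi$ is independent of $\widetilde A_i$, we have $\Pr(|\xi^Tv|<u)\le u^2$. So outside a fourth event, all the vectors $x=v/(\xi^Tv)$ satisfy

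$$1/M\le\|x\|\le(n/\delta)^{O(1)}.$$

Take them as the columns of $X_i$. The corresponding row of $X_i^{-1}$ has norm $\|\Pi\|/\|x\|\le M\|\Pi\|$. This proves the theorem with $K=(n/\delta)^{O(1)}a^2$. ∎

## 3. The merge step

Fix $\alpha>\omega$. Two $k\times k$ matrices with $b$-bit entries can be multiplied to absolute accuracy $2^{-b}$ in $k^\alpha\operatorname{poly}(b,\log k)$ bit operations [9]. We also use the following published result.

**Dense diagonalization** [3, Theorem 1.6]. Given $T\in\mathbb C^{N\times N}$ with $\|T\|\le1$, and $\delta>0$, a randomized algorithm uses $N^\alpha\operatorname{polylog}(N/\delta)$ bit operations. With probability at least $1-14/N$ it returns $W$ and a diagonal $\Theta$ such that
$$\|T-W\Theta W^{-1}\|\le\delta,\qquad\|W\|\|W^{-1}\|\le32N^{2.5}/\delta.$$

**Lemma 7.** Let $T$ have order $N$, with $28\le N\le1/\varepsilon$ and $\|T\|\le1/\varepsilon$. In $N^\alpha\operatorname{polylog}(1/\varepsilon)$ bit operations, with failure probability at most $\varepsilon^2$, one can compute a diagonal $\Theta$, a matrix $W$ with column norms in $[1/2,2]$, and an $\varepsilon$-approximation of $W^{-1}$, such that $\|T-W\Theta W^{-1}\|\le\varepsilon$.

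*Proof.* Scale $T$ and run the dense algorithm with tolerance a large fixed power of $\varepsilon$. It succeeds with probability at least $1/2$. Rescale the columns of $W$. After a successful run, $\|W^{-1}\|\le\varepsilon^{-O(1)}$.

The iteration $Y\leftarrow Y(2I-WY)$, started at $W^*/(4N)$, squares the residual $I-WY$ at each step. It therefore gives $W^{-1}$ to any accuracy $\varepsilon^{O(1)}$ in $O(\log(1/\varepsilon))$ steps, using $O(\log(1/\varepsilon))$ bits. The Frobenius norms of $Y$, $I-WY$ and $T-W\Theta Y$ then certify the result. Repeat at most $O(\log(1/\varepsilon))$ times, until a run is certified. ∎

Call an $m\times m$ matrix *$k$-compressed* if it is given as a sum of terms of the following kind. Each term is supported on an index set $\mathcal I\times\mathcal J$ and is stored as the product of an $|\mathcal I|\times k$ matrix and a $k\times|\mathcal J|$ matrix. The entries have $\operatorname{polylog}(1/\varepsilon)$ bits, and

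$$\sum_{\text{terms}}(|\mathcal I|+|\mathcal J|+k)\le(m+k)\operatorname{polylog}(1/\varepsilon).$$

Up to logarithmic factors, applying such a matrix or its adjoint to a vector costs $(m+k)k$. Applying it to $k$ vectors costs $(m+k)k^{\alpha-1}$, by cutting the factors into $k\times k$ blocks.

**Proposition 8.** There is an absolute constant $c_0$ with the following property. Let

$$B=D+UV^*=C\Lambda C^{-1},\qquad\mathbf 1^TC=\mathbf 1^T,$$

where $D,\Lambda\in\mathbb C^{m\times m}$ are diagonal and $U,V\in\mathbb C^{m\times k}$. Let $K\ge\max(m,k,2)$ be a power of two that bounds the norms of $D,U,V,\Lambda,C,C^{-1}$. Suppose that $\operatorname{gap}(D)\ge1/K$, $\operatorname{gap}(B)\ge1/K$, and $2^{-K}\le\varepsilon\le K^{-c_0}$.

Given $K$, $\varepsilon$ and $\varepsilon$-approximations of $D,U,V$, one can compute $K^{c_0}\varepsilon$-approximations of $\Lambda$, $C$ and $C^{-1}$, for some common ordering of the eigenvalues. The last two are $k$-compressed. The cost is $(m+k)k^{\alpha-1}\operatorname{polylog}(1/\varepsilon)$ bit operations, and the failure probability is at most $\varepsilon$.

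*Proof.* Write $a\lesssim b$ for $a\le K^{O(1)}b$, and $P\approx P'$ for $\|P-P'\|\lesssim\varepsilon$. The implied exponents are absolute and do not depend on $c_0$, which is chosen last. Put $p=\lceil\log_2(1/\varepsilon)\rceil$, so that $28\le p\le K$.

Let $d_j$ and $\lambda_i$ be the diagonal entries of $D$ and $\Lambda$. Let $u_j^T$ be the rows of $U$ and $v_j$ the columns of $V^*$. Let $x_i$ be the columns of $C$ and $w_i^T$ the rows of $C^{-1}$.

**Step 1: a quadtree.** Let $\hat d_j$ be the given approximation of $d_j$. For a square $Q$ with centre $c_Q$ and side $s_Q$, define its near set

$$N(Q)=\{j:|\hat d_j-c_Q|<9s_Q\}.$$

Start from the square $[-K,K]^2$, which contains the spectrum of $B$ and whose near set contains every index. Split a square into four whenever $|N(Q)|>k$.

A square that is split has two near points, so $1/K\le18s_Q+2\varepsilon$. Hence every square has side at least $1/(40K)$, and the depth is $O(\log K)$.

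Near sets shrink down the tree. For a non-root square put $R(Q)=N(\operatorname{parent}Q)\setminus N(Q)$, and put $R(\text{root})=\emptyset$. The complement of $N(Q)$ is the disjoint union of the sets $R(Q')$ over the squares $Q'\supseteq Q$ of the tree.

Each index is near $O(1)$ squares on each level, so $O(m/k)$ squares are split on each level. Therefore

$$\sum_Q\bigl(|N(Q)|+|R(Q)|+k\bigr)=O((m+k)\log K).\tag{6}$$

If $j\notin N(Q)$, then $|d_j-c_Q|\ge8s_Q$. For such $j$ and for $|z-c_Q|\le4s_Q$, the geometric series gives

$$\frac1{z-d_j}\approx-\sum_{\ell=0}^{p-1}\left(\frac{z-c_Q}{4s_Q}\right)^{\ell}\frac{(4s_Q)^\ell}{(d_j-c_Q)^{\ell+1}}.\tag{7}$$

The disc $|z-c_Q|\le4s_Q$ lies in the corresponding disc of every ancestor of $Q$.

As in the fast multipole method, compute for every $Q$ and every $\ell<p$ the $k\times k$ matrix

$$\sum_{j\in R(Q)}\frac{(4s_Q)^\ell}{(d_j-c_Q)^{\ell+1}}\,v_ju_j^T.\tag{8}$$

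Each is the product of a $k\times|R(Q)|$ matrix and an $|R(Q)|\times k$ matrix. By (6), the total cost is within the stated bound.

**Step 2: a small matrix for each leaf.** Fix a leaf with centre $c$, side $s$ and near set $N$, so that $|N|\le k$. Let $F$ be the complement of $N$, and let $\Omega$ be the disc $|z-c|\le2s$. Subscripts $N$ and $F$ select the corresponding rows, or the corresponding diagonal block of $D$. Put

$$f(z)=V_F^*(z-D_F)^{-1}U_F=\sum_{j\in F}\frac{v_ju_j^T}{z-d_j}.$$

We replace the poles of $f$ by the $p$ points $\zeta_a=c+4s\,e^{2\pi\mathrm i a/p}$, by setting

$$f_p(z)=\frac1p\sum_{a=1}^p\frac{(c-\zeta_a)f(\zeta_a)}{z-\zeta_a}.$$

This is the trapezoidal rule for Cauchy's integral. By partial fractions, it sends the function $1/(z-d)$ to

$$\frac1{z-d}\left[\frac1{1-\left(\frac{z-c}{4s}\right)^p}-\frac1{1-\left(\frac{d-c}{4s}\right)^p}\right].$$

The bracket is $1+O(2^{-p})$ when $z\in\Omega$ and $|d-c|\ge8s$. Hence $f_p\approx f$ on $\Omega$.

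Let $Z=\zeta_1I_k\oplus\dots\oplus\zeta_pI_k$. Let $U_Z$ be a stack of $p$ copies of $I_k$, and let $V_Z^*$ be the block row with blocks $(c-\zeta_a)f(\zeta_a)/p$. Then $V_Z^*(z-Z)^{-1}U_Z=f_p(z)$. Define

$$D'=D_N\oplus Z,\qquad U'=\begin{bmatrix}U_N\\U_Z\end{bmatrix},\qquad V'=\begin{bmatrix}V_N\\V_Z\end{bmatrix},\qquad T=D'+U'V'^*.$$

The order of $T$ is between $p$ and $(p+1)k$, and all these matrices have norm $\lesssim1$.

Compute the values $f(\zeta_a)$ from (7) and the matrices (8) of the leaf and its ancestors. This takes $O(p^2k^2\log K)$ arithmetic operations. Apply Lemma 7 to the resulting approximation of $T$. Its outputs satisfy

$$W\Theta W^{-1}=T+E,\qquad E\approx0.$$

The cost per leaf is $k^\alpha\operatorname{polylog}(1/\varepsilon)$. By (6), the total cost and the total failure probability are within the stated bounds.

**Step 3: the small matrix has the correct local spectrum.** For any square matrix $D$, and $B=D+UV^*$, block elimination gives

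$$\begin{bmatrix}z-D&-U\\-V^*&I\end{bmatrix}^{-1}=\begin{bmatrix}I\\V^*\end{bmatrix}(z-B)^{-1}\begin{bmatrix}I&U\end{bmatrix}+\begin{bmatrix}0&0\\0&I\end{bmatrix}.\tag{9}$$

The bordered matrix on the left has determinant $\det(z-B)$. For our $B$ and for $z\in\Omega$, eliminating the indices in $F$ leaves the Schur complement

$$L(z)=\begin{bmatrix}z-D_N&-U_N\\-V_N^*&I-f(z)\end{bmatrix}.$$

Thus $\det L(z)=\det(z-B)/\det(z-D_F)$, and $L(z)^{-1}$ is a principal submatrix of (9). The residue of $L^{-1}$ at an eigenvalue $\lambda_i\in\Omega$ is $a_ib_i^T$, where

$$a_i=\begin{bmatrix}(x_i)_N\\V^*x_i\end{bmatrix},\qquad b_i^T=\begin{bmatrix}(w_i)_N^T&w_i^TU\end{bmatrix}.$$

Let $\Delta(z)$ be the distance from $z$ to the spectrum of $B$. We have $\|(z-B)^{-1}\|\le K^2/\Delta(z)$, and $\Delta=O(K)$ on $\Omega$. So $\|L(z)^{-1}\|\lesssim1/\Delta(z)$ on $\Omega$.

Now compare the two matrices

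$$H(z)=\begin{bmatrix}z-D'&-U'\\-V'^*&I-f(z)+f_p(z)\end{bmatrix},\qquad \widehat H(z)=\begin{bmatrix}z-D'-E&-U'\\-V'^*&I\end{bmatrix}.$$

They satisfy $H\approx\widehat H$ on $\Omega$, and $\det\widehat H(z)=\det(z-\Theta)$.

Eliminating the block $z-Z$ from $H(z)$ gives exactly $L(z)$. Moreover $\|(z-Z)^{-1}\|\le1/(2s)\lesssim1$ on $\Omega$. Three facts follow on $\Omega$:

- The zeros of $\det H$ are the eigenvalues of $B$, and they are simple.
- $L^{-1}$ is the principal submatrix of $H^{-1}$ obtained by deleting the indices of $Z$.
- $\|H(z)^{-1}\|\lesssim1/\Delta(z)$, by block inversion.

By a Neumann series, there is $\tau\lesssim\varepsilon$ with the following property. If $z\in\Omega$ and $\Delta(z)\ge\tau$, then every matrix on the segment from $H(z)$ to $\widehat H(z)$ is invertible, and

$$\|\widehat H(z)^{-1}\|\lesssim\frac1{\Delta(z)},\qquad\|\widehat H(z)^{-1}-H(z)^{-1}\|\lesssim\frac\varepsilon{\Delta(z)^2}.\tag{10}$$

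In particular:

**(a)** Every diagonal entry of $\Theta$ in $\Omega$ is within $\tau$ of an eigenvalue of $B$.

Put $\sigma=1/(80K)\le s/2$, and take $c_0$ large enough that $\tau<\sigma$. If $|\lambda_i-c|\le3s/2$, then the disc $|z-\lambda_i|\le\sigma$ lies in $\Omega$, and $\Delta=\sigma$ on its boundary. The determinants of $H$ and $\widehat H$ have the same winding number on that boundary. Together with (a), this gives:

**(b)** If $|\lambda_i-c|\le3s/2$, then exactly one diagonal entry $\theta$ of $\Theta$ is within $\sigma$ of $\lambda_i$, and $|\theta-\lambda_i|\le\tau$.

For this $\theta$, let $x'$ be the corresponding column of $W$ and $w'^T$ the corresponding row of $W^{-1}$. By (9), the residue of $\widehat H^{-1}$ at $\theta$ is

$$\begin{bmatrix}x'\\V'^*x'\end{bmatrix}\begin{bmatrix}w'^T&w'^TU'\end{bmatrix}.$$

Integrate around $|z-\lambda_i|=\sigma$ and use (10). The first bound gives $\|w'\|\lesssim1$, because $\|x'\|\ge1/2$. The second bound shows that the vectors

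$$\hat a=\begin{bmatrix}x'_N\\V'^*x'\end{bmatrix},\qquad\hat b^T=\begin{bmatrix}w_N'^{\,T}&w'^TU'\end{bmatrix}$$

satisfy

$$\|\hat a\|,\|\hat b\|\lesssim1,\qquad\hat a\hat b^T\approx a_ib_i^T.\tag{11}$$

**Step 4: collecting the eigenvalues.** Each leaf reports the triples $(\theta,\hat a,\hat b)$ for which $|\theta-c|\le s$. By (a) and (b), each report is within $\tau$ of some $\lambda_i$ and satisfies (11). Every $\lambda_i$ lies in some leaf, hence within $s/\sqrt2$ of its centre, and so it is reported.

To remove duplicates, sort the reports into the cells of a grid of mesh $1/(8K)$. Two reports belong to the same eigenvalue exactly when their cells coincide or touch. Keep one report $(\theta_i,\hat a_i,\hat b_i)$ for each eigenvalue. Then $\operatorname{diag}(\theta_i)\approx\Lambda$.

**Step 5: eigenvectors.** For the leaf that supplied report $i$, put

$$\Phi(z)=I_N\oplus(z-D_F)^{-1}U_F,\qquad\Psi(z)=I_N\oplus V_F^*(z-D_F)^{-1}.$$

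The right and left eigenvector equations, restricted to $F$, give $x_i=\Phi(\lambda_i)a_i$ and $w_i^T=b_i^T\Psi(\lambda_i)$. On $\Omega$, the norms and Lipschitz constants of $\Phi$ and $\Psi$ are $\lesssim1$. Define

$$\tilde x_i=\Phi(\theta_i)\hat a_i,\qquad\tilde w_i^T=\hat b_i^T\Psi(\theta_i).$$

By (11),

$$\|\tilde x_i\|,\|\tilde w_i\|\lesssim1,\qquad\tilde x_i\tilde w_i^T\approx x_iw_i^T.\tag{12}$$

We store these vectors in compressed form. Let $J(Q)$ be the set of $i$ whose report came from a leaf inside $Q$, so that $\sum_Q|J(Q)|=O(m\log K)$. The matrix with columns $\tilde x_i$ is partitioned into blocks of two kinds.

- For a leaf $Q$, the block $N(Q)\times J(Q)$ has at most $k$ rows and is read off from the $\hat a_i$. It forms one term.
- For any $Q$, the block $R(Q)\times J(Q)$ has entries $u_j^Ty_i/(\theta_i-d_j)$, where $y_i$ consists of the last $k$ entries of $\hat a_i$. By (7) it is, up to an error $\lesssim\varepsilon$, a sum of $p$ explicit products of inner dimension $k$.

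By (6), this is a $k$-compressed approximation. The matrix with rows $\tilde w_i^T$ is treated in the same way.

It remains to normalize. Compute all the numbers $\kappa_i=\mathbf 1^T\tilde x_i$ by one matrix-vector product. Since $\mathbf 1^Tx_i=w_i^Tx_i=1$, relation (12) gives

$$\kappa_i\tilde w_i^T\approx w_i^T,\qquad\kappa_i(\tilde w_i^Tx_i)\approx1,\qquad\tilde x_i(\tilde w_i^Tx_i)\approx x_i.$$

Hence $1/|\kappa_i|\lesssim1$ and $\tilde x_i/\kappa_i\approx x_i$. Scaling the columns by $1/\kappa_i$ and the rows by $\kappa_i$ gives $k$-compressed approximations of $C$ and $C^{-1}$.

**Rounding.** The tree and the reports were defined from the numbers actually computed, namely $\hat d_j$, $W$ and $\Theta$. No exact comparison of unknown quantities is needed.

Outside Lemma 7, every quantity is obtained in a bounded number of stages. A stage forms sums of $K^{O(1)}$ terms, products of two numbers of modulus $\lesssim1$, reciprocals of numbers of modulus at least $K^{-O(1)}$, or powers with exponent at most $p\le K$ of numbers of modulus at most $1$. Each stage amplifies errors by a factor $\lesssim1$. So evaluating the formulas on the approximate data, with $O(\log(1/\varepsilon))$ bits, adds errors $\lesssim\varepsilon$. Taking $c_0$ larger than all the implied exponents completes the proof. ∎

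## 4. Proof of Theorem 1

Take $\alpha=\omega+\eta/4$ and $\nu=\max\{1,\lceil(\eta/4)\log_2r\rceil\}$. Then $\beta\le2r^{\eta/4}$, and Theorem 6 holds with $K=(n/\delta)^{O(1/\eta)}$. Enlarge $K$ to a power of two that exceeds $n^2/\delta$ and a suitable absolute constant.

Regard each Gaussian variable as the Box–Muller transform of two infinite strings of random bits. Except with probability $2^{-b}$, its value to accuracy $2^{-b}$ is computable from $O(b)$ of these bits in $\operatorname{poly}(b)$ time. The algorithm reads only such approximations, with $b=\operatorname{polylog}(n/\delta)$. The analysis refers to the exact matrices of Theorem 6, whose conclusions we now assume.

**The recursion.** We start from $\Lambda_0=\widetilde A_0$ and $X_0=\operatorname{diag}(\xi)^{-1}$. For $i\ge1$, put $C_i=X_{i-1}^{-1}X_i$. This matrix is block diagonal with respect to $\mathcal Q_i$, and

$$\mathbf 1^TC_i=\xi^TX_{i-1}C_i=\xi^TX_i=\mathbf 1^T.$$

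Writing $|_t$ for the diagonal block on $t\in\mathcal Q_i$, we have

$$(C_i\Lambda_iC_i^{-1})|_t=\Lambda_{i-1}|_t+\bigl(X_{i-1}^{-1}|_t\,\widetilde U_t\bigr)\bigl(X_{i-1}^*|_t\,\widetilde V_t\bigr)^*.\tag{13}$$

By Theorem 6, this is an instance of Proposition 8 with $m=|t|$, $k=2\rho_t$, and $K^2$ in place of $K$.

The algorithm maintains approximations of $\Lambda_i$ and of the factors in

$$X_i=X_0C_1\cdots C_i,\qquad X_i^{-1}=C_i^{-1}\cdots C_1^{-1}X_0^{-1}.$$

At stage $i$ it applies the stored factors to $\widetilde U_t$ and $\widetilde V_t$ to obtain the data in (13). It then calls Proposition 8 for each $t\in\mathcal Q_i$. Within each block, we order the columns of $X_i$ as the algorithm orders them.

**Accuracy.** Let $\varepsilon_i$ bound the errors in $\Lambda_i$ and in the two products representing $X_i$ and $X_i^{-1}$. The exact matrices have norm at most $K$, and the exact factors have norm at most $K^2$. So the data in (13) are obtained with error $K^{O(1)}\varepsilon_{i-1}$; an extra $O(q\log K)$ bits absorb the rounding errors made in applying the factors. By Proposition 8 we may take

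$$\varepsilon_i=K^{c_1}\varepsilon_{i-1}$$

with an absolute constant $c_1$.

Choose $\varepsilon_0=K^{-c_2(q+1)}$ for a sufficiently large constant $c_2$. Then $\varepsilon_q\le K^{-10}$, and every call meets the upper bound on $\varepsilon$ in Proposition 8. The lower bound also holds, because

$$\log_2(1/\varepsilon_0)=O(\log n\log K)\le K^2.$$

This estimate also shows that all numbers have $\operatorname{polylog}(n/\delta)$ bits.

Let $\Lambda,X,Y$ be the final approximations of $\Lambda_q,X_q,X_q^{-1}$. Then $X$ is invertible and $\|X^{-1}-X_q^{-1}\|\le2K^2\varepsilon_q$. Hence $\|X\|,\|X^{-1}\|\le2K$, $\|Y-X^{-1}\|\le\delta$, and

$$\|A-X\Lambda X^{-1}\|\le\|A-\widetilde A_q\|+O(K^4\varepsilon_q)\le\delta.$$

The sampling and the at most $nq$ calls to Proposition 8 fail with total probability less than $\delta/2$. Together with Theorem 6, this gives failure probability at most $\delta$.

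**Cost.** We omit polylogarithmic factors. By (5), the rank $k=2\rho_t$ at node $t$ satisfies $k\le2\beta r$ and $k\le2h|t|$. So the call at $t$ costs $|t|(\beta r)^{\alpha-1}$.

The two compressed factors at $t$ are later applied, at most $q$ times, to at most $2\beta r$ vectors. Take these vectors in groups of $k$. Since $\alpha\ge2$, each application costs

$$\lceil2\beta r/k\rceil\,|t|\,k^{\alpha-1}=O\bigl(|t|(\beta r)^{\alpha-1}\bigr).$$

Summing over the nodes gives

$$n(\beta r)^{\alpha-1}=O\bigl(nr^{(1+\eta/4)(\omega-1+\eta/4)}\bigr)=O(nr^{\omega-1+\eta}).$$

Applying $X$ or $Y$ to one vector costs $n\beta r=O(nr^{1+\eta})$. A run that exceeds the time bound is stopped and counted as a failure. ∎

**Classical multiplication.** With $\alpha=3$ and $\nu=1$, the same proof gives cost $nr^2\operatorname{polylog}(n/\delta)$, and matrix-vector products in $nr\operatorname{polylog}(n/\delta)$. The backward error is unchanged. The bound on $\|X\|$ and $\|X^{-1}\|$ becomes $(n/\delta)^{O(1)}n^{O(\log r)}$.

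## 5. Proofs of the corollaries

Whenever a block below is produced with more than $|t|$ columns, we multiply it out and take $V_t=I$.

### Proof of Corollary 2

**Diagonal plus low rank.** Put $U,V$ at the root of (1), and a zero column at every other node.

**Banded and sparse matrices.** Call indices $a\ne b$ adjacent if $A_{ab}\ne0$ or $A_{ba}\ne0$. Say that the ordering has *width* $w$ if, for every $a$, at most $w$ indices $b\le a$ are adjacent to an index larger than $a$.

At each node, the upper off-diagonal block then has at most $w$ nonzero rows, and the lower one has at most $w$ nonzero columns. These rows and columns, together with coordinate vectors, give (1) with $r\le2w$.

A banded matrix has $w\le k$. For a planar graph, apply the Lipton–Tarjan separator algorithm [13] recursively, and list each separator before the two parts it separates. This takes nearly linear time and gives

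$$w=\sum_{j\ge0}O\Bigl(\sqrt{(2/3)^jn}\Bigr)=O(\sqrt n).$$

**Toeplitz plus Hankel matrices.** It is well known that a trigonometric transform gives such matrices small numerical off-diagonal rank; see [14, 6] for the Toeplitz case. Here is an explicit construction.

Let $J$ be the tridiagonal matrix with zero diagonal and ones on both neighbouring diagonals. Let $S$ be the symmetric orthogonal sine transform, so that

$$SJS=\operatorname{diag}(x_a),\qquad x_a=2\cos\frac{a\pi}{n+1}.$$

The matrix $JA-AJ$ vanishes outside its first and last rows and columns. It therefore equals $GH^T$ for explicit $G,H$ with four columns. Thus $A'=SAS$ satisfies

$$A'_{ab}=\frac{\bigl((SG)(SH)^T\bigr)_{ab}}{x_a-x_b}\qquad(a\ne b).$$

The $x_a$ decrease, with gaps $\Omega(n^{-2})$.

Let $t_1$ precede its sibling $t_2$, and put $x_*=\max_{b\in t_2}x_b$. Divide $t_1$ into $O(\log n)$ groups according to the integer $\ell$ with $2^\ell\le x_a-x_*<2^{\ell+1}$. On such a group, the Taylor series of $1/(x_a-x_b)$ in the variable $x_a$, about $x_*+\frac32 2^\ell$, has ratio at most $1/3$ for every $b\in t_2$. Truncate it after $O(\log(n/\delta))$ terms, and treat the block $t_2\times t_1$ in the same way.

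This represents the off-diagonal part of $A'$ in the form (1), to any accuracy $(\delta/n)^{O(1)}$. The rank is $O(\log n\log(n/\delta))$, and the generator entries can be taken of size $n^{O(1)}$. The diagonal of $A'$ is obtained by subtracting the row sums of this representation from $SAS\mathbf 1$.

All products with $S$ and $A$ are done by the FFT. Apply Theorem 1, and return $SX$ and $YS$ in factored form. ∎

### Proof of Corollary 3

The case $dk=1$ is immediate. Otherwise, replace $P_d$ by $P_d'=P_d+\gamma G$, where $G$ is Gaussian and $\gamma$ is a sufficiently large fixed power of $\delta/(dk)$.

By Cramer's rule, each entry of $P_d'^{-1}$ almost surely has the form $1/(\gamma g+c)$, where $g$ is an entry of $G$ and $c$ is independent of $g$. By (2) and Gaussian tail bounds, with probability at least $1-\delta/2$,

$$\|P_d'-P_d\|\le\delta,\qquad\|P_d'^{-1}\|\le(dk/\delta)^{O(1)}.$$

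Let $S$ be the $d\times d$ block shift with $I_k$ on the block superdiagonal. Put $B=e_d\otimes I_k$ and $R=P_d'^{-1}[P_0\ \cdots\ P_{d-1}]$. The block companion matrix of $P_d'^{-1}\bigl(P_d'x^d+\sum_{i<d}P_ix^i\bigr)$ is

$$C=S-BR.$$

It is banded plus rank $k$, so it has a representation (1) of rank at most $3k$. For any $\varepsilon=(\delta/(dk))^{O(1)}$, Theorem 1 gives the exact eigenvalues of some $C+E$ with $\|E\|\le\varepsilon$. The cost is as stated, and the failure probability is at most $\delta/2$.

It remains to move $E$ onto the coefficients. Put $S'=S+E$. Since $\|S\|\le1$, we have $\|S'^i-S^i\|=O(d\varepsilon)$ for $i\le d$. Hence

$$\mathcal K=[S'^{d-1}B\ \ \cdots\ \ S'B\ \ B]=I+O(d^2\varepsilon).$$

Let $W_1$ be the first block row of $\mathcal K^{-1}$, and let $W$ have block rows $W_i=W_1S'^{i-1}$ for $1\le i\le d$. Then $W=I+O(d^3\varepsilon)$. For $i<d$ we have $W_iB=0$, and therefore

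$$W_i(C+E)=W_i(S'-BR)=W_{i+1}.$$

So $W(C+E)W^{-1}$ is again a block companion matrix $S-B\widetilde R$, with

$$\|\widetilde R-R\|=O\bigl(d^3(1+\|C\|)\varepsilon\bigr).$$

Set $\widetilde P_d=P_d'$ and $[\widetilde P_0\ \cdots\ \widetilde P_{d-1}]=P_d'\widetilde R$. If $\varepsilon$ is a sufficiently large fixed power of $\delta/(dk)$, then $\|\widetilde P_i-P_i\|\le\delta$ for all $i$. The computed numbers are the eigenvalues of $S-B\widetilde R$, which are exactly the zeros of $\det\sum_i\widetilde P_ix^i$. ∎

## References

1. M. Aizenman, S. Molchanov. Localization at large disorder and at extreme energies: an elementary derivation. *Comm. Math. Phys.* 157 (1993).
2. J. Aurentz, T. Mach, L. Robol, R. Vandebril, D. S. Watkins. Fast and backward stable computation of eigenvalues and eigenvectors of matrix polynomials. *Math. Comp.* 88 (2019).
3. J. Banks, J. Garza-Vargas, A. Kulkarni, N. Srivastava. Pseudospectral shattering, the sign function, and diagonalization in nearly matrix multiplication time. *Found. Comput. Math.* 23 (2023). arXiv:1912.08805.
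4. D. A. Bini, L. Gemignani, F. Tisseur. The Ehrlich–Aberth method for the nonsymmetric tridiagonal eigenvalue problem. *SIAM J. Matrix Anal. Appl.* 27 (2005).
5. D. A. Bini, L. Robol. Quasiseparable Hessenberg reduction of real diagonal plus low rank matrices and applications. arXiv:1501.07812.
6. S. Chandrasekaran, M. Gu, X. Sun, J. Xia, J. Zhu. A superfast algorithm for Toeplitz systems of linear equations. *SIAM J. Matrix Anal. Appl.* 29 (2007).
7. M. J. Colbrook. Deterministic regularisation of the nonsymmetric eigenproblem. arXiv:2611.28614.
8. J. J. M. Cuppen. A divide and conquer method for the symmetric tridiagonal eigenproblem. *Numer. Math.* 36 (1981).
9. J. Demmel, I. Dumitriu, O. Holtz, R. Kleinberg. Fast matrix multiplication is stable. *Numer. Math.* 106 (2007).
10. L. Gemignani, L. Robol. Fast Hessenberg reduction of some rank structured matrices. *SIAM J. Matrix Anal. Appl.* 38 (2017).
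11. L. Greengard, V. Rokhlin. A fast algorithm for particle simulations. *J. Comput. Phys.* 73 (1987).
12. M. Gu, S. C. Eisenstat. A divide-and-conquer algorithm for the symmetric tridiagonal eigenproblem. *SIAM J. Matrix Anal. Appl.* 16 (1995).
13. R. J. Lipton, R. E. Tarjan. A separator theorem for planar graphs. *SIAM J. Appl. Math.* 36 (1979).
14. P. G. Martinsson, V. Rokhlin, M. Tygert. A fast algorithm for the inversion of general Toeplitz matrices. *Comput. Math. Appl.* 50 (2005).
15. N. Minami. Local fluctuation of the spectrum of a multidimensional Anderson tight binding model. *Comm. Math. Phys.* 177 (1996).
16. G. Moroz. New data structure for univariate polynomial approximation and applications to root isolation, numerical multipoint evaluation, and other problems. *FOCS* 2021. arXiv:2106.02505.
17. X. Ou, J. Xia. SuperDC: stable superfast divide-and-conquer eigenvalue decomposition. arXiv:2108.04209.
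18. V. Y. Pan. Univariate polynomials: nearly optimal algorithms for numerical factorization and root-finding. *J. Symbolic Comput.* 33 (2002).
19. T. Parshakova, T. Hastie, E. Darve, S. Boyd. Factor fitting, rank allocation, and partitioning in multilevel low rank matrices. arXiv:2310.19214.
20. R. Shah, S. Silwal. Smoothed analysis of the condition number under low-rank perturbations. arXiv:2009.01986.
21. R. Shah, N. Srivastava, E. Zeng. Sparse pseudospectral shattering. arXiv:2411.19926.
22. J. Vogel, J. Xia, S. Cauley, V. Balakrishnan. Superfast divide-and-conquer method and perturbation analysis for structured eigenvalue solutions. *SIAM J. Sci. Comput.* 38 (2016).
23. X. Ye, J. Xia, R. H. Chan, S. Cauley, V. Balakrishnan. A fast contour-integral eigensolver for non-Hermitian matrices. *SIAM J. Matrix Anal. Appl.* 38 (2017).
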